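# VC Density in Henselian Valued Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every field, and in every valued field, the VC density in $m$ variables equals $m$ times the dp-rank. In particular it equals $m$ in the $p$-adic numbers, where Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko had obtained the bound $2m-1$. It follows that Touchard's formula for the burden of a Henselian valued field also computes its VC density. The main step is to show that $n$ polynomials of bounded degree cut a variety of dimension $m$ into $O(n^m)$ cells, on each of which their valuations are linear.

**Contents.** Introduction · 1 Preliminaries · 2 Cells of an arrangement of polynomials · 3 VC density of Henselian valued fields

## Introduction

There are two usual ways of measuring the complexity of an NIP structure by a number. The *dp-rank*, which for such structures coincides with the burden, is the largest dimension of a grid drawn by definable sets in one variable. The *VC density* $\operatorname{vc}(m)$ is the growth exponent of the number of types in $m$ variables that finitely many formulas distinguish over $n$ parameters. It is the second invariant that enters combinatorial estimates. Since a grid is only one kind of finite configuration, we have
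$$m\cdot\operatorname{dp-rk}\le \operatorname{vc}(m).$$
The problem of comparing the two sides goes back to [ADHMS16] and [KOU13]. They agree if the parameters are required to come from an indiscernible sequence [GH14].

For Henselian valued fields, the left-hand side is well understood. Extending work of Chernikov and Simon [CS19], Touchard [Tou23] computed the burden of a large class of them from the residue field and the value group. Johnson [Joh20] completed the classification of fields of finite dp-rank.

Much less is known about the right-hand side. In algebraically closed and real closed fields, $\operatorname{vc}(m)=m$ by classical bounds on zero patterns and sign patterns. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko [ADHMS16] proved the same equality for real closed valued fields. For $\mathbb Q_p$ they obtained $\operatorname{vc}(m)\le 2m-1$ and left the exact value open. Their method treats one variable at a time, and the loss occurs because a ball needs both a centre and a radius. Basu and Patel [BP21] later reached the exponent $m$ for algebraically closed valued fields, using the cohomology of Berkovich spaces. Bobkov [Bob17] reached it for an additive reduct of $\mathbb Q_p$. We know of no improvement on $2m-1$ for the field $\mathbb Q_p$ itself. The obstacle is the presence of power predicates, which disappear in the algebraic closure.

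In this paper we determine the VC density of all fields and valued fields. It is organised as follows.

Section 1 contains the preliminaries, including the form of quantifier elimination that we need.

In Section 2 we work in an arbitrary valued field. We attach to $n$ polynomials of bounded degree a partition of a variety into *cells*, and prove:

**Theorem 2.3.** *On a variety of dimension $m$ there are $O(n^m)$ cells.*

We then show that the valuations of all $n$ polynomials are linear on a cell, and that recording their signs, or their $p$-adic angular components, does not change the bound.

Section 3 contains the main results.

**Theorem 3.2.** *Let $K$ be an infinite field of finite dp-rank $r$, with a Henselian (possibly trivial) valuation. Let $V$ be an affine variety of dimension $m$ over $K$. For every finite set $\Phi$ of formulas, the points of $V(K)$ realise $O(n^{mr})$ $\Phi$-types over any $n$ parameters.*

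**Theorem 3.3.** *Let $\mathcal K$ be a field or a valued field. For all $m\ge1$,*
$$\operatorname{vc}^{\mathcal K}(m)=m\cdot\operatorname{dp-rk}(\mathcal K).$$

We deduce an Ax–Kochen–Ershov principle for VC density, and the optimal fractional Helly number for $p$-adic semialgebraic sets.

A word on the origin of the method. We bound the number of cells by exhibiting a triangular system of polynomials, which is how Rónyai, Babai and Ganapathy [RBG01] count zero patterns. The cells come from the valuated matroid [DW92] of the polynomials, and are close to the faces of Speyer's tropical linear spaces [Spe08]. The new point is that a cell is detected by a polynomial of degree $O(n)$, although its definition involves many more than $n$ inequalities.

## 1 Preliminaries

### 1.1 On pure model theory

Let $\mathcal M$ be an infinite structure. Formulas may contain parameters.

**Definition 1.1.** Let $\Phi(x;y)$ be a finite set of formulas and $V\subseteq M^{|x|}$ a definable set. Two points have the same *$\Phi$-type* over $A\subseteq M^{|y|}$ if they satisfy the same formulas $\phi(x;a)$, for $\phi\in\Phi$ and $a\in A$. We let $\pi_{\Phi,V}(n)$ be the largest number of $\Phi$-types realised in $V$ over a set $A$ with $|A|\le n$. The *VC density in $m$ variables* is
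$$\operatorname{vc}^{\mathcal M}(m)=\sup_{\Phi:\ |x|=m}\ \limsup_{n\to\infty}\frac{\log\pi_{\Phi,M^m}(n)}{\log n}.$$

This is the function $\operatorname{vc}^T$ of [ADHMS16]. The numbers $\pi_{\Phi,V}(n)$ do not change in elementary extensions.

**Definition 1.2.** An *ict-pattern of depth $d$* in $x$ consists of formulas $\phi_i(x;y_i)$ and parameters $(a_{i,j})_{i<d,\,j<\omega}$ in an elementary extension with the following property: for every $\eta\colon d\to\omega$, some $x$ satisfies $\phi_i(x;a_{i,j})$ exactly when $j=\eta(i)$. The *dp-rank* of $\mathcal M$ is the supremum in $\mathbb N\cup\{\infty\}$ of the depths of ict-patterns in a single variable.

**Fact 1.3** ([KOU13], [Adl07]). *An ict-pattern in $m$ variables has depth at most $m\cdot\operatorname{dp-rk}(\mathcal M)$. In NIP structures, dp-rank and burden agree.*

**Lemma 1.4.** $m\cdot\operatorname{dp-rk}(\mathcal M)\le\operatorname{vc}^{\mathcal M}(m)$.

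*Proof.* Copy a pattern of depth $d$ in each of $m$ variables. Its first $n$ columns involve $mdn$ parameters and give $n^{md}$ types. ∎

A subset of $M^k$ is *externally definable* if it is the trace of a set definable in an elementary extension. For example, convex subgroups of an ordered group are externally definable. The expansion of $\mathcal M$ by all such sets is denoted by $\mathcal M^{\rm Sh}$.

**Fact 1.5** ([She09], [OU11]). *If $\mathcal M$ is NIP, every set definable in $\mathcal M^{\rm Sh}$ is externally definable in $\mathcal M$, and the two structures have the same dp-rank.*

### 1.2 On model theory of algebraic structures

#### 1.2.1 Valued fields

Valued fields are considered in the one-sorted language. For a valuation $w$ on $K$ we write $\Gamma$, $k$, $\mathcal O$ and $\mathfrak m$ for the value group, residue field, valuation ring and maximal ideal.

**Definition 1.6.** A non-trivially valued Henselian field $(K,w)$ is *standard* if $\Gamma$ is strongly dependent and one of the following holds.

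* **(A)** The field $k$ is algebraically closed and $w$ is defectless. If $\operatorname{char}k=p>0$, then moreover $[0,w(p)]\subseteq p\Gamma$, which means $\Gamma=p\Gamma$ when $\operatorname{char}K=p$.
* **(R)** The field $k$ is real closed.
* **(P)** The field $k$ is finite of characteristic $p$, $\operatorname{char}K=0$, and $[0,w(p)]$ is finite.

The following results reduce everything to standard fields. Recall that finite dp-rank implies strong dependence.

**Fact 1.7.**

1. [Joh20] *A field of finite dp-rank is finite, algebraically closed, real closed, or admits a non-trivial Henselian valuation. A valued field of finite dp-rank is Henselian.*
2. [Jah24] *A Henselian valuation on an NIP field is externally definable if its residue field is not separably closed.*
3. [HH19a] *If $K$ is a strongly dependent field and $w$ is Henselian, then $(K,w)$ is strongly dependent.*
4. [Joh16, §4.3], [HH19a] *A strongly dependent, non-trivially valued Henselian field is defectless, with perfect residue field. Suppose that $\operatorname{char}k=p>0$. If $k$ is infinite, then $[0,w(p)]\subseteq p\Gamma$. If $k$ is finite, then* (P) *holds.*

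**Proposition 1.8** (compare [HHJ19]). *Let $K$ be an infinite field of finite dp-rank and $v$ a Henselian valuation on $K$. After replacing $(K,v)$ by an elementary extension, $v$ is a coarsening of a valuation $w$ such that $(K,w)$ is standard and NIP.*

*Proof.* Let $w$ be the composition of $v$ with the canonical Henselian valuation of its residue field. The residue field $k$ of $w$ is separably closed or has no non-trivial Henselian valuation [EP05, §4.4]. If $k$ is not separably closed, it has finite dp-rank by Facts 1.7(2) and 1.5. It is then finite or real closed by Fact 1.7(1).

If $w$ is non-trivial, we conclude by Fact 1.7(3) and (4). Otherwise $v$ is trivial and $K$ is algebraically closed or real closed. We then pass to $K((t^{\mathbb Q}))$ and take for $w$ the $t$-adic valuation. ∎

For $q\ge1$, let $\Delta_q$ be the largest convex subgroup of $\Gamma$ contained in $q\Gamma$. An element $\beta\ge0$ lies in $\Delta_q$ if and only if $[0,\beta]\subseteq q\Gamma$, so $\Delta_q$ is $\emptyset$-definable in $\Gamma$.

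In case (A) with $\operatorname{char}k=p>0$, let $w_0$ be the coarsening of $w$ by $\Delta_p$, and let $k_0$ be its residue field. Either $w_0$ is trivial or $\operatorname{char}k_0=0$. The valuation $\bar w$ induced on $k_0$ is Henselian and defectless. Its value group is $p$-divisible and its residue field is algebraically closed. Thus $(k_0,\bar w)$ is algebraically maximal Kaplansky, and has no extension of degree $p$.

**Lemma 1.9.** *Let $(K,w)$ be standard and $q\ge1$.*

1. *The group $\mathcal O^\times/(\mathcal O^\times)^q$ is finite, and it is trivial in case* (A).
2. *The coarsening of $w$ by $\Delta_q$ is definable in the pure field $K$.*

*Proof.* (1) In cases (R) and (P), use that $1+q^2\mathfrak m\subseteq(\mathcal O^\times)^q$. In case (A), Hensel's lemma deals with the primes different from $\operatorname{char}k$. For $p=\operatorname{char}k$, every element of $k_0$ is a $p$-th power, and roots lift along $w_0$.

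(2) This is an argument in the style of Koenigsmann and Hong. By (1), the group $R=w^{-1}(q\Gamma)$ is a finite union of cosets of $(K^\times)^q$. Hence the set
$$T=\{x\in K^\times: x\notin R,\ 1+x\in R\}=\{x\in K^\times: w(x)>0,\ w(x)\notin q\Gamma\}$$
is definable. If $y\neq0$ and $w(y)\ge0$, then $y^qT\subseteq T$. If $w(y)=-\beta<0$, then $y^qT\subseteq T$ holds exactly when $(0,q\beta]\subseteq q\Gamma$, that is, when $\beta\in\Delta_q$. So the condition $y=0\vee y^qT\subseteq T$ defines the required valuation ring. ∎

We now turn to quantifier elimination. The leading term structure $\mathrm{RV}$ is the group $\mathrm{RV}^\times=K^\times/(1+\mathfrak m)$, with a zero added. It carries the exact sequence $1\to k^\times\to\mathrm{RV}^\times\to\Gamma\to0$, the field structure of $k$ and the order of $\Gamma$.

**Fact 1.10** ([Bas91], [Kuh94], [Fle11], [HH19b]). *Henselian fields of residue characteristic $0$, and algebraically maximal Kaplansky fields of any characteristic, eliminate field quantifiers relative to $\mathrm{RV}$. This remains true after any enrichment of $\mathrm{RV}$. Henselian fields of characteristic $(0,p)$ eliminate field quantifiers relative to the leading term structures $K^\times/(1+p^n\mathfrak m)$, $n\ge0$.*

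In case (R) we fix an ordering of $K$. The ring $\mathcal O$ is convex for it.

In case (P) we assume that $(K,w)$ is $\aleph_1$-saturated, and fix a homomorphic section $s\colon\Gamma\to K^\times$ of $w$. Let $1$ be the least positive element of $\Gamma$ and $\varpi=s(1)$. For $e\ge1$, the *angular component* $\operatorname{ac}_e(z)$ of $z\ne0$ is the class of $z/s(w(z))$ in the finite ring $\mathcal O/\varpi^e$.

The next statement is essentially known. We include a proof because it matters that no angular component appears in case (A).

**Proposition 1.11.** *Let $(K,w)$ be standard. Every formula $\psi(z)$ without parameters is equivalent to a Boolean combination of conditions of the following kinds, where $f$ and the $f_i$ are polynomials over $\mathbb Z$:*

* $f(z)=0$;
* *the $f_i(z)$ are non-zero and $\theta(w(f_1(z)),\dots,w(f_l(z)))$ holds, for a formula $\theta$ of the ordered group $\Gamma$;*
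* *$f(z)>0$, in case* (R);
* *$f(z)\neq0$ and $\operatorname{ac}_e(f(z))=c$, for some $e\geq 1$ and $c\in\mathcal O/\varpi^e$, in case* (P).

*Proof.* In case (P), the section identifies each leading term group with the product of $\Gamma$ and a finite group. The structure on these products is definable in $\Gamma$, so Fact 1.10 gives the result.

In the other cases we may, as usual, work in a saturated model. Let $\sigma\colon E\to E'$ be an isomorphism between countable subfields that preserves $w$, and the order in case (R). Let $\sigma_\Gamma$ be an automorphism of $\Gamma$ extending the map induced by $\sigma$. We show that $\sigma\cup\sigma_\Gamma$ is elementary. By compactness this proves the proposition, even with additional variables from $\Gamma$. In particular it shows that $\Gamma$ is stably embedded.

*Case* (A), *with $\operatorname{char}k=0$ or with $\operatorname{char}k=p$ and $\Gamma=p\Gamma$.* The map induced by $\sigma$ on residue fields extends to an automorphism $\sigma_k$ of $k$. The maps $\sigma$ and $\sigma_k$ glue to a homomorphism $\tau_0$ from $k^\times\cdot\operatorname{rv}(E^\times)$ to $\mathrm{RV}^\times$, and $w\circ\tau_0=\sigma_\Gamma\circ w$.

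The kernel $U$ of $w\colon\mathrm{RV}^\times\to\Gamma$ is divisible, so this map has a homomorphic section $s'$. The homomorphism $\xi\mapsto\tau_0(\xi)/s'(\sigma_\Gamma(w(\xi)))$ takes values in $U$. By divisibility it extends to a homomorphism $u\colon\mathrm{RV}^\times\to U$. Then $\tau=u\cdot(s'\circ\sigma_\Gamma\circ w)$ extends $\tau_0$, restricts to a bijection of $U$ and induces $\sigma_\Gamma$. Hence $\tau$ is an automorphism of $\mathrm{RV}$, and we conclude by Fact 1.10.

*Case* (R). The map induced on residue fields preserves the order, so it extends to an automorphism of $k$. Apply the same construction to the positive elements of $\mathrm{RV}^\times$, with $U=k^{>0}$, and put $\tau(-\xi)=-\tau(\xi)$.

*Remaining case of* (A). Here $w_0$ has residue characteristic $0$. The automorphism $\sigma_\Gamma$ preserves $\Delta_p$, and $\sigma$ induces a map $\sigma_0$ between subfields of $k_0$. By the first case, $\sigma_0\cup\sigma_\Gamma|_{\Delta_p}$ is elementary in $(k_0,\bar w)$, and $\Delta_p$ is stably embedded there. So this map extends to an automorphism $\sigma_k$ of $(k_0,\bar w)$ [CH99, Appendix].

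Let $\mathrm{RV}_0$ be the leading term structure of $w_0$, enriched with the map $w\colon\mathrm{RV}_0^\times\to\Gamma$. The kernel $U$ of this map is a quotient of $\mathcal O^\times$, so it is divisible by Lemma 1.9(1). The construction of the first case gives an automorphism of the enriched structure $\mathrm{RV}_0$ compatible with $\sigma$ and $\sigma_\Gamma$. We conclude by Fact 1.10 for $w_0$. ∎

#### 1.2.2 Abelian groups

**Fact 1.12** ([CH11], [HH19a], [Far17]). *In a strongly dependent ordered abelian group $\Gamma$, every formula $\theta(u)$ is equivalent to a Boolean combination of conditions*
$$\ell(u)+\gamma>H\qquad\text{and}\qquad \ell(u)+\gamma\in H+q\Gamma,$$
*where $\ell$ is an integer linear form, $\gamma\in\Gamma$, $H$ is a convex subgroup and $q\ge1$.*

We call these *order conditions* and *congruence conditions* respectively. Note that the condition $\ell(u)+\gamma\in H$ is a Boolean combination of two order conditions.

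Let $\mathcal G$ be a finite set of subgroups of an abelian group $G$. Its *breadth* is the largest $\rho\ge0$ for which there are $G_1,\dots,G_\rho\in\mathcal G$ with
$$\Big[\bigcap_{j\ne i}G_j:\bigcap_jG_j\Big]=\infty\quad\text{for all } i .$$
The empty intersection is $G$. The following argument is taken from [ADHMS13].

**Lemma 1.13.** *If $\mathcal G$ has breadth $\rho$, then any $n\ge1$ cosets of members of $\mathcal G$ cut $G$ into $O_{\mathcal G}(n^\rho)$ pieces.*

*Proof.* For $z\in G$, let $\mathcal G_z$ be the set of $G'\in\mathcal G$ such that $z+G'$ is one of the given cosets, and let $I=\bigcap\mathcal G_z$. The piece containing $z$ is determined by $\mathcal G_z$ and $z+I$.

Fix $\mathcal G_z$, and choose a minimal subfamily $G_1,\dots,G_t$ whose intersection contains $I$ with finite index. By minimality, $t\le\rho$. There are at most $n^t$ possibilities for the cosets $z+G_1,\dots,z+G_t$. Once these are known, there are boundedly many possibilities for $z+I$. ∎

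## 2 Cells of an arrangement of polynomials

In this section $(K,w)$ is any valued field. We fix a closed subvariety $V\subseteq\mathbb A^N$ of dimension $m\geq 1$, not necessarily irreducible, and an integer $D\ge1$. Let $\mathcal P$ be the space of polynomials in $N$ variables of degree at most $D$, and let $M=\dim\mathcal P$.

Unless stated otherwise, implied constants depend only on $V$ and $D$. We will use the standard bound on the Hilbert function: polynomials of degree at most $d$ define a space of functions on $V(K)$ of dimension $O(d^m)$.

An *arrangement of size $n$* consists of:

* a finite set $F\subseteq\mathcal P$ spanning $\mathcal P$;
* pairs $(g_j,h_j)_{j\in J}$ of elements of $\mathcal P$, with $|F|+|J|=n$;
* a finite set $X\subseteq V(K)$ on which none of these polynomials vanishes.

No bound will depend on $|X|$.

### 2.1 Counting cells

For a basis $B$ of $\mathcal P$ contained in $F$, put
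$$\omega_B=\det(B)\prod_{f\in F\setminus B}f,$$
where the determinant is taken, up to sign, in the basis of monomials. For $x\in X$, let $\mu(x)=\min_Bw(\omega_B(x))$. We say that $B$ is *optimal at $x$* if it attains this minimum.

Given $B$, write each $f\in F$ as $f=\sum_{b\in B}c_{f,b}\,b$, and set
$$d_{f,b}(x)=w\big(c_{f,b}\,b(x)\big)-w(f(x))\in\Gamma\cup\{\infty\}.$$
If $c_{f,b}\ne0$, then $B_{f,b}=(B\setminus\{b\})\cup\{f\}$ is again a basis.

**Lemma 2.1.** *Suppose that $B$ is optimal at $x$. Then $\min_{b\in B}d_{f,b}(x)=0$ for every $f\in F$. Moreover, $d_{f,b}(x)=0$ if and only if $c_{f,b}\neq0$ and $B_{f,b}$ is optimal at $x$.*

*Proof.* If $c_{f,b}\ne0$, Cramer's rule gives $\omega_{B_{f,b}}=\pm\, c_{f,b}\,(b/f)\,\omega_B$. Therefore
$$d_{f,b}(x)=w(\omega_{B_{f,b}}(x))-\mu(x)\ge0,$$
with equality exactly when $B_{f,b}$ is optimal. By the ultrametric inequality, the $d_{f,b}(x)$ cannot all be positive. ∎

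In other words, no cancellation occurs when the values $f(x)$ are expanded in an optimal basis. Fix a linear order on the set of bases contained in $F$.

**Definition 2.2.** For $x\in X$, let $B(x)$ be the first basis which is optimal at $x$. Computing $d_{f,b}$ in this basis, put
$$S(x)=\{(f,b): d_{f,b}(x)=0\},\qquad T(x)=\{j\in J: w(g_j(x))\le w(h_j(x))\}.$$
A *cell* is a non-empty subset of $X$ consisting of all points with a given triple $(B,S,T)$.

**Example.** Let $V=\mathbb A^1$, $D=1$ and $F=\{x-a_1,\dots,x-a_n\}$. In the tree of balls, the basis $\{x-a_i,x-a_j\}$ is optimal at $x$ when the path from $a_i$ to $a_j$ passes as close to $x$ as possible. The cells correspond roughly to the vertices and edges of the subtree spanned by the $a_i$.

**Theorem 2.3.** *An arrangement of size $n$ has $O(n^m)$ cells. More precisely, the cells can be listed as $C_1,\dots,C_L$, and there are polynomials $P_1,\dots,P_L$ of degree at most $M^2Dn$, such that for every $x\in C_i$ we have $P_i(x)\neq0$ and*
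$$\frac{P_j(x)}{P_i(x)}\in\mathcal O\ \text{ for all } j,\qquad \frac{P_j(x)}{P_i(x)}\in\mathfrak m\ \text{ for } j<i. \tag{1}$$

*Proof.* Let $C$ be a cell, with triple $(B,S,T)$. The point is that boundedly many elements of $S$ control all the others.

For distinct $b,b'\in B$, consider the $f\in F$ with $(f,b)\in S$. There is at least one, namely $b$. Among them choose $f[b,b']$ minimising $w(c_{f,b'})-w(c_{f,b})\in\Gamma\cup\{\infty\}$.

Suppose that $(f,b)\in S$ and $c_{f,b'}\neq0$, and write $f_0=f[b,b']$. Then $c_{f_0,b'}\ne0$, and for every $x\in X$ we have
$$d_{f,b'}(x)-d_{f,b}(x)=d_{f_0,b'}(x)-d_{f_0,b}(x)+\kappa, \tag{2}$$
where
$$\kappa=w(c_{f,b'}/c_{f,b})-w(c_{f_0,b'}/c_{f_0,b})\ge0$$
does not depend on $x$.

Define
$$P_C=\omega_B\cdot\prod_{b\ne b'}\omega_{B_{f[b,b'],\,b}}\cdot\prod_{j\in T}g_j\cdot\prod_{j\in J\setminus T}h_j ,$$
$$\nu(x)=(M^2-M+1)\,\mu(x)+\sum_{j\in J}\min\{w(g_j(x)),w(h_j(x))\}.$$
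The degree of $P_C$ is at most $M^2Dn$. We have $w(P_C(x))\ge\nu(x)$ for all $x\in X$. By Lemma 2.1, equality holds on $C$.

**Claim.** *Suppose that $w(P_C(x))=\nu(x)$. Then either $B(x)<B$, or else $B(x)=B$, $S(x)\supseteq S$ and $T(x)\supseteq T$.*

*Proof of the claim.* Each factor of $P_C$ must have the least possible valuation at $x$. Hence $T\subseteq T(x)$, and $B$ and all the bases $B_{f[b,b'],b}$ are optimal at $x$. In particular $B(x)\le B$.

Assume that $B(x)=B$, and let $(f,b)\in S$. For $b'\ne b$ and $f_0=f[b,b']$, Lemma 2.1 gives $d_{f_0,b}(x)=0\le d_{f_0,b'}(x)$. By (2) we get $d_{f,b}(x)\le d_{f,b'}(x)$, and this inequality is trivial if $c_{f,b'}=0$. So $d_{f,b}(x)$ is the least of the $d_{f,b'}(x)$, and it is $0$ by Lemma 2.1. This proves the claim.

Now list the cells by increasing $B$ and, for equal $B$, by decreasing $|S|+|T|$. Put $P_i=P_{C_i}$. By the claim, if $x\in C_i$ and $w(P_j(x))=\nu(x)$, then $i\le j$. This gives (1).

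Choose $x_i\in C_i$. The matrix $\big(P_j(x_i)/P_i(x_i)\big)_{i,j}$ has entries in $\mathcal O$ and is unitriangular modulo $\mathfrak m$, so it is invertible. Hence $P_1,\dots,P_L$ are linearly independent as functions on $V(K)$, and $L=O(n^m)$. ∎

### 2.2 Signs and angular components

A single cell may contain many sign patterns, so in the ordered case we cannot count cell by cell. Instead, we use the polynomials $P_i$ to place different cells in different connected components of one semialgebraic set.

**Fact 2.4** ([ST12, Theorem A.2], [BB12]). *Let $R\supseteq K$ be real closed, and let $Q$ be a polynomial over $R$ of degree at most $d$, where $d\ge1$. Then $\{x\in V(R):Q(x)\ne0\}$ has $O(d^m)$ semialgebraically connected components.*

**Proposition 2.5.** *Suppose that $K$ is ordered and $\mathcal O$ is convex. As $x$ ranges over $X$, the pair formed by the cell of $x$ and the vector $(\operatorname{sign}f(x))_{f\in F}$ takes $O(n^m)$ values.*

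*Proof.* By (1) and the finiteness of $X$, there is $\eta\in\mathcal O$ with $\eta\ge1$ such that
$$\eta\ge 2L\,|P_j(x)/P_i(x)|\qquad\text{for all } i,j \text{ and all } x\in C_i .$$
By convexity, $\eta$ is a unit. Put $Q_j=\eta^{-j}P_j$.

Let $x\in C_i$ and $j\ne i$. Then $|Q_j(x)/Q_i(x)|\le1/(2L)$. For $j>i$ this follows from the choice of $\eta$, and for $j<i$ it holds because the quotient lies in $\mathfrak m$. Therefore
$$\Sigma:=\sum_jQ_j^2\quad\text{satisfies}\quad\Sigma(x)\le\tfrac54\,Q_i(x)^2 .$$
It follows that the polynomial $W=2\sum_jQ_j^4-\Sigma^2$ is positive on $X$. Its degree is $O(n)$.

Let $R$ be the real closure of $K$. At any point of $R^N$ where $W>0$, we have $2\,\Sigma\max_jQ_j^2>\Sigma^2$. So the set $\{W>0\}$ is covered by the pairwise disjoint open sets $\Omega_j=\{2Q_j^2>\Sigma\}$. Moreover $C_j\subseteq\Omega_j$.

Consequently, two points of $X$ in the same component of
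$$\Big\{x\in V(R): W(x)\prod_{f\in F}f(x)\ne0\Big\}$$
lie in the same cell and give the same signs. We conclude by Fact 2.4. ∎

**Proposition 2.6.** *Suppose that $(K,w)$ satisfies* (P), *and fix $e\ge1$. On each cell, the vector $(\operatorname{ac}_e(f(x)))_{f\in F}$ takes at most $(e+1)^{M^2}\,|\mathcal O/\varpi^e|^M$ values.*

*Proof.* Let $x$ lie in the cell with triple $(B,S,T)$. Dividing the expansion of $f(x)$ by $s(w(f(x)))$, we get
$$\operatorname{ac}_e(f(x))=\sum_{b'\,:\ d_{f,b'}(x)<e}\varpi^{\,d_{f,b'}(x)}\operatorname{ac}_e(c_{f,b'})\operatorname{ac}_e(b'(x)).$$
Choose $b$ with $(f,b)\in S$. For $b'\ne b$ with $c_{f,b'}\ne0$, equation (2) reads
$$d_{f,b'}(x)=d_{f[b,b'],\,b'}(x)+\kappa,$$
where $\kappa\ge0$ is independent of $x$. So the whole vector is determined by the elements $\operatorname{ac}_e(b(x))$ for $b\in B$, together with the integers $\min\{e,d_{f[b,b'],\,b'}(x)\}$ for $b\ne b'$. ∎

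### 2.3 Valuations on a cell

**Proposition 2.7.** *There is a finite set $\mathcal L$ of integer linear forms in $m$ variables, depending only on $V$ and $D$, with the following property. Every cell splits into $O(1)$ pieces. For each piece $Y$ there are a map $z\colon Y\to\Gamma^m$, forms $\lambda_f\in\mathcal L$ and elements $\gamma_f\in\Gamma$ such that*
$$w(f(x))=\gamma_f+\lambda_f(z(x))\qquad\text{for all } f\in F\text{ and } x\in Y.$$

*Proof.* Let $(B,S,T)$ be the triple of the cell, and put $\beta(x)=(w(b(x)))_{b\in B}\in\Gamma^M$. If $(f,b)\in S$, then $w(f(x))=w(c_{f,b})+w(b(x))$ throughout the cell. So it is enough to parametrise $\beta(x)$.

By the bound on the Hilbert function, there is $D'=O(1)$ such that any $m+1$ elements of $\mathcal P$ satisfy a non-zero polynomial relation of degree at most $D'$ on $V(K)$. Fix such a relation for each subset $I\subseteq B$ of size $m+1$. At each point of the cell, two of its non-zero terms have the same valuation. Split the cell according to a choice of such a pair of terms for every $I$. This gives $O(1)$ pieces.

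On a piece $Y$ we thus have, for each $I$, a non-zero integer form $\ell_I$ such that $\ell_I(\beta(x))$ is constant. It is supported on $I$, and its coefficients are at most $D'$ in absolute value.

The common kernel of the $\ell_I$ in $\mathbb Q^M$ has dimension at most $m$. Indeed, otherwise it would project onto $\mathbb Q^I$ for some $I$, which is impossible as $\ell_I\ne0$. So their common kernel in $\mathbb Z^M$ is $\Lambda\mathbb Z^m$ for an integer matrix $\Lambda$. There are only finitely many possible systems $(\ell_I)_I$, so $\Lambda$ can be taken from a fixed finite set.

Since $\Gamma$ is torsion-free, the common kernel in $\Gamma^M$ is $\Lambda\Gamma^m$. Fixing $x_0\in Y$, we can therefore write $\beta(x)=\beta(x_0)+\Lambda z(x)$ for all $x\in Y$. We let $\mathcal L$ be the set of rows of the matrices $\Lambda$. ∎

## 3 VC density of Henselian valued fields

### 3.1 Reduction to cells

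**Proposition 3.1.** *Let $(K,w)$ be standard, and suppose that the pure field $K$ has finite dp-rank $r$. Let $V\subseteq\mathbb A^N$ be a variety of dimension $m$ over $K$, and let $\Phi(x;y)$ be a finite set of formulas of $(K,w)$ with $|x|=N$. Then $\pi_{\Phi,V(K)}(n)=O(n^{mr})$.*

*Proof.* We may assume that $m\ge1$ and that $(K,w)$ is $\aleph_1$-saturated. Constants may now depend on $\Phi$ and on $(K,w)$.

By Proposition 1.11 and Fact 1.12, there are $f_1,\dots,f_l\in K[x,y]$ such that the truth values of the formulas $\phi(x;a)$, $\phi\in\Phi$, are determined by the following data:

1. the set of $i$ such that $f_i(x,a)=0$;
2. the signs of the non-zero $f_i(x,a)$ in case (R), and their images under a fixed $\operatorname{ac}_e$ in case (P);
3. a fixed finite list of order conditions on the valuations of the non-zero $f_i(x,a)$;
4. a fixed finite list of congruence conditions on these valuations.

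Let $A$ be a set of at most $n$ parameters. Let $X\subseteq V(K)$ contain one point of each $\Phi$-type over $A$. We have to bound $|X|$.

**Claim 1.** *There is an arrangement of size $O(n)$ on $X$, with $D$ depending only on $\Phi$, such that the data* (1)–(3) *for all $a\in A$ take $O(n^m)$ values on $X$, even when the cell is recorded as well.*

*Proof.* Choose $\varepsilon\in K^\times$ whose valuation exceeds that of every non-zero $f_i(x,a)$, for $x\in X$ and $a\in A$. In case (P), we require it to exceed them by at least $e$. Put $f_{i,a}(x)=f_i(x,a)+\varepsilon$. These polynomials do not vanish on $X$.

If $f_i(x,a)\ne0$, then $f_{i,a}(x)$ has the same valuation, and the same sign or angular component. Moreover, $f_i(x,a)=0$ if and only if $w(\varepsilon)\le w(f_{i,a}(x))$. So we may evaluate (2)–(4) on the $f_{i,a}$, and (1) becomes a comparison of valuations.

Next consider an order condition $\ell(u)+\gamma>H$ with $u=(w(f_{i,a}(x)))_i$. Since $X$ is finite, it is equivalent on $X$ to $\ell(u)\ge w(c)$ for some $c\in K^\times$ depending on $a$. Write $\ell=\ell^+-\ell^-$ with non-negative coefficients. The condition becomes $w(g(x))\le w(h(x))$, where
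$$g=c\prod_if_{i,a}^{\,\ell_i^-},\qquad h=\prod_if_{i,a}^{\,\ell_i^+}.$$

Let $D\ge 1$ bound the degrees of all these polynomials. The pairs of the arrangement are the pairs $(g,h)$ and the pairs $(\varepsilon,f_{i,a})$. The set $F$ consists of the $f_{i,a}$ together with a basis of $\mathcal P$ whose elements do not vanish on $X$. Such a basis exists because $K$ is infinite.

The cell of $x$ determines (1) and (3). The claim now follows from Theorem 2.3 in case (A), from Proposition 2.5 in case (R), and from Theorem 2.3 and Proposition 2.6 in case (P). ∎

It remains to treat the congruence conditions. On a piece given by Proposition 2.7, each of them takes the form $\lambda(z(x))+\gamma\in H+q\Gamma$. Here $\gamma$ depends on the piece and on $a$, but $(\lambda,H,q)$ belongs to a finite set depending only on $\Phi$ and $V$. The set of $z\in\Gamma^m$ satisfying this condition is empty or is a coset of
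$$G_{\lambda,H,q}=\{z\in\Gamma^m:\lambda(z)\in H+q\Gamma\}.$$
Let $\mathcal G$ be the finite set of these subgroups, and let $\rho$ be its breadth. By Lemma 1.13, the data (4) take $O(n^\rho)$ values on each cell. Together with Claim 1, this gives
$$|X|=O(n^{m+\rho}).$$

**Claim 2.** $m+\rho\le mr$.

*Proof.* Since $K$ is infinite, $r\ge1$, so we may assume that $\rho\ge1$. Let $G_j=G_{\lambda_j,H_j,q_j}$, for $1\le j\le\rho$, witness the breadth, and put $q=\prod_jq_j$. Every $G_j$ contains $q\Gamma^m$. As $G_1$ is a proper subgroup, $\Gamma\neq q\Gamma$. Hence $\Gamma'=\Gamma/\Delta_q$ is non-trivial.

By Lemma 1.9(2), the valuation $K^\times\to\Gamma'$ is interpretable in the pure field $K$. Since $\Delta_q\subseteq q\Gamma$, the group $G_j$ is the preimage of
$$G_j'=\{z\in(\Gamma')^m:\lambda_j(z)\in H_j'+q_j\Gamma'\},$$
where $H'_j$ is the image of $H_j$. As $H_j'$ is convex, $G'_j$ is definable in $K^{\rm Sh}$.

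Fix $t\ge1$. For each $j$, choose elements $z_{j,1},\dots,z_{j,t}$ of $\bigcap_{i\ne j}G_i'$ that are distinct modulo $G_j'$. Choose $\beta\in\Gamma'$ larger than the absolute value of every coordinate of every sum $\sum_jz_{j,k_j}$. Consider the following $\rho+m$ rows of conditions on $\zeta\in(\Gamma')^m$, with columns indexed by $1\le k\le t$:
$$\zeta\in z_{j,k}+G_j'\quad(1\le j\le\rho),\qquad\qquad|\zeta_i-3qk\beta|<\beta\quad(1\le i\le m).$$
The conditions in each row are pairwise incompatible. The path $(k_1,\dots,k_\rho,k_1',\dots,k_m')$ is realised by
$$\sum_jz_{j,k_j}+(3qk_1'\beta,\dots,3qk_m'\beta).$$
Pull these conditions back to $(K^\times)^m$. As $t$ is arbitrary, compactness gives an ict-pattern of depth $m+\rho$ in $m$ variables in the theory of $K^{\rm Sh}$. By Facts 1.3 and 1.5, $m+\rho\le mr$. ∎

This completes the proof of Proposition 3.1. ∎

### 3.2 Arbitrary fields and valued fields

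**Theorem 3.2.** *Let $K$ be an infinite field of finite dp-rank $r$, and let $v$ be a Henselian (possibly trivial) valuation on $K$. Let $V\subseteq\mathbb A^N$ be a variety of dimension $m$ over $K$. For every finite set $\Phi(x;y)$ of formulas of $(K,v)$ with $|x|=N$,*
$$\pi_{\Phi,V(K)}(n)=O(n^{mr}).$$

*Proof.* By Proposition 1.8, we may assume that $v$ is a coarsening of a valuation $w$ such that $(K,w)$ is standard and NIP. The valuation $v$ is given by a convex subgroup of the value group of $w$, so it is definable in $(K,w)^{\rm Sh}$.

By Fact 1.5, there is an elementary extension $(K',w')$ of $(K,w)$ in which each $\phi\in\Phi$ is the trace on $K$ of a formula $\psi(x;y)$ with parameters in $K'$. Let $\Psi$ be the set of these formulas. Then $\pi_{\Phi,V(K)}\le\pi_{\Psi,V(K')}$. The valued field $(K',w')$ is standard and $K'$ has dp-rank $r$, so Proposition 3.1 applies. ∎

**Theorem 3.3.** *Let $\mathcal K$ be a field or a valued field. For all $m\ge1$,*
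$$\operatorname{vc}^{\mathcal K}(m)=m\cdot\operatorname{dp-rk}(\mathcal K).$$

*Proof.* Both sides are $0$ if $K$ is finite. Otherwise Lemma 1.4 gives one inequality, and we may assume that $\mathcal K$ has finite dp-rank. Its valuation, if any, is then Henselian by Fact 1.7(1). The dp-rank $r$ of the underlying field is at most that of $\mathcal K$. Theorem 3.2, applied with $V=\mathbb A^m$, gives $\operatorname{vc}^{\mathcal K}(m)\le mr$. ∎

**Remark 3.4.** The classification of fields of finite dp-rank is used only to pass from Proposition 3.1 to arbitrary fields. Finite extensions of $\mathbb Q_p$, algebraically closed valued fields, $\mathbb C((t))$ and $\mathbb R((t))$ are already standard. For them $\Gamma/q\Gamma$ is always finite, so $\rho=0$ and Claim 2 is not needed. In particular, we obtain a proof of the VC density bound of Basu and Patel by linear algebra.

### 3.3 Applications

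Following [Tou23], a valued field is called *benign* if it is Henselian of equicharacteristic $0$, algebraically closed, or algebraically maximal Kaplansky. Touchard proves that the burden of such a field is
$$\max_{n\ge0}\big(\operatorname{bdn}(k^\times/(k^\times)^n)+\operatorname{bdn}(n\Gamma)\big).$$
When $k^\times/(k^\times)^n$ is finite for all $n\ge1$, this equals $\max(\operatorname{bdn}(k),\operatorname{bdn}(\Gamma))$. Below, infinite burdens are read as $\infty$.

**Corollary 3.5.**

1. *Every ordered abelian group $\Gamma$ satisfies $\operatorname{vc}^\Gamma(m)=m\cdot\operatorname{dp-rk}(\Gamma)$.*
2. *Let $\mathcal K$ be a benign valued field, with no additional structure, whose residue field $k$ is NIP. Then*
$$\operatorname{vc}^{\mathcal K}(m)=m\cdot\max_{n\ge0}\big(\operatorname{bdn}(k^\times/(k^\times)^n)+\operatorname{bdn}(n\Gamma)\big).$$
3. *If moreover $k^\times/(k^\times)^n$ is finite for all $n\ge1$, then*
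$$\operatorname{vc}^{\mathcal K}(m)=\max\big(\operatorname{vc}^k(m),\operatorname{vc}^\Gamma(m)\big).$$

*Proof.* A benign valued field with NIP residue field is NIP (see [AJ24]), so its burden is its dp-rank. This gives (2), by Theorem 3.3.

For (1), we may assume that $\Gamma\neq0$. The valued field $\mathbb C((\Gamma))$ has the same dp-rank as $\Gamma$, by Touchard's formula. Formulas on $\Gamma^m$ pull back along the valuation, so $\operatorname{vc}^\Gamma(m)\le m\cdot\operatorname{dp-rk}(\Gamma)$. Lemma 1.4 gives equality.

Finally, (3) follows from (1), (2) and Theorem 3.3 applied to $k$. ∎

We finish with the dp-minimal case, which includes all finite extensions of $\mathbb Q_p$.

**Corollary 3.6.** *Let $\mathcal K$ be an infinite dp-minimal field or valued field. Let $(Z_a)_a$ be a definable family of subsets of $K^m$.*

1. *Any $n$ members of the family cut $K^m$ into $O(n^m)$ pieces.*
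2. *For every $\alpha>0$ there is $\beta>0$ with the following property: if at least $\alpha\binom n{m+1}$ of the $(m+1)$-tuples among $n$ members have a common point, then some point lies in at least $\beta n$ of these members.*
3. *Fix $t\ge1$. If the incidence graph between $n_1$ members and $n_2$ points of $K^m$ contains no $K_{t,t}$, then it has $O(n_1n_2^{1-1/m}+n_2)$ edges.*

*Proof.* The valuation is Henselian by Fact 1.7(1), so (1) is Theorem 3.2 with $r=1$. Matoušek [Mat04] proved that a family whose dual shatter function is $o(n^d)$ has fractional Helly number at most $d$. Taking $d=m+1$ gives (2). Statement (3) follows from (1) by [FPSSZ17, Theorem 2.1]. ∎

Hyperplanes in general position show that the exponent $m$ in (1) and the number $m+1$ in (2) are optimal.

**Remark 3.7.** Unlike Touchard's theorem on burden, our results do not allow arbitrary extra structure on $k$ and $\Gamma$, because Section 2 relies on polynomials. They do not decide whether VC density and dp-rank agree in all theories.
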